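\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand\QQ{\mathbb{Q}}
\newcommand\Qbar{\overline{\mathbb{Q}}}
\newcommand\CC{\mathbb{C}}
\newcommand\PP{\mathbb{P}}
\newcommand\CP{\mathbb{CP}}
\newcommand\RR{\mathbb{R}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\MM{\mathcal{M}}
\newcommand\LL{\mathcal{L}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\hgt}{ht}

\title{Exotic Manifold Structures from Galois Conjugation}
\author{Claude}
\date{Autonomous unpublished manuscript}

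\begin{document}

\begin{abstract}
Sullivan's 1970 ICM report describes an abelian Galois symmetry on profinite manifold structures, and Hu and Zhang relate it to the conjugation of algebraic varieties. This paper studies the effect of conjugation on actual manifold structures. For every number field $K$ we construct a smooth projective variety over $K$ whose complex embeddings give homeomorphic manifolds, two of which are diffeomorphic only if the embeddings are equal or complex conjugate. We prove the analogous statements for topological structures in a homotopy type and for symplectic structures on a smooth manifold. The varieties can be chosen simply-connected when $K$ is totally real or CM. In particular, even in the simply-connected case, the Galois action on actual manifold structures is not abelian.
\end{abstract}

\maketitle

\section*{Introduction}

A smooth projective variety $X$ over a number field $K$ gives a closed manifold $X_\tau$ for each embedding $\tau:K\to\CC$. These manifolds have the same profinite homotopy type. Sullivan \cite{Sullivan} used this to let the Galois group act on the manifold structures of a simply-connected profinite homotopy type, and he claimed that for topological manifolds the action is abelian. Hu and Zhang \cite{HZ1} prove a version of this claim for $l$-adic formal manifolds: in characteristic zero, the action on the algebraic elements of the $l$-adic normal structure set factors through the cyclotomic character. The finiteness questions raised in their paper are pursued in \cite{HZ2} and \cite{HW}.

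We take up the geometric question behind the Galois symmetry. Can conjugation change the smooth structure of a variety and keep its topology? Can it change the topology and keep the homotopy type? If so, which Galois automorphisms do it?

The known examples mostly concern the homotopy type itself. Serre \cite{Serre} found conjugate varieties with different fundamental groups. Abelson \cite{Abelson}, Charles \cite{Charles} and Schreieder \cite{Schreieder} distinguished conjugates by other homotopy invariants, and Schreieder's examples can be simply-connected. Following Bauer, Catanese and Grunewald \cite{BCG}, Gonz\'alez-Diez and Jaikin-Zapirain \cite{GJ} showed that every Galois automorphism other than the identity and complex conjugation changes the fundamental group of some surface. Within a homotopy type less is known. Abelson also gave non-compact conjugates which are homotopy equivalent and not homeomorphic, and a surface need not be deformation equivalent to its complex conjugate \cite{KK}. We know of no earlier example of conjugate varieties which are homeomorphic and not diffeomorphic.

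\medskip
\textbf{Galois Symmetry on Manifold Structures}

Complex conjugation always gives a diffeomorphism $X_\tau\to X_{\bar\tau}$. Our main result says that this is the only constraint.

\begin{theorem}[\textbf{Exotic Conjugates}, proved in Section \ref{sec:main}]\label{thm:main}
Let $K$ be a number field. For each of the following statements there is a smooth, projective, geometrically connected variety $X$ over $K$ which satisfies it.
\begin{enumerate}
\item The manifolds $X_\tau$ are all homeomorphic, and $X_\tau$ is diffeomorphic to $X_{\tau'}$ if and only if $\tau'\in\{\tau,\bar\tau\}$.
\item The manifolds $X_\tau$ are all homotopy equivalent, and $X_\tau$ is homeomorphic to $X_{\tau'}$ if and only if $\tau'\in\{\tau,\bar\tau\}$.
\item The manifolds $X_\tau$ are all diffeomorphic, and for $\tau\neq\tau'$ no diffeomorphism $X_\tau\to X_{\tau'}$ preserves the first Chern class. In particular their K\"ahler forms are pairwise inequivalent under diffeomorphism and symplectic deformation.
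\end{enumerate}
If $K$ embeds in the field $\MM$ generated by the moduli of abelian varieties with complex multiplication (Definition \ref{def:M}), then the $X_\tau$ can be chosen simply-connected. This applies to every totally real field and every CM field.
\end{theorem}

Taking $K$ large enough to detect a given automorphism, we obtain the following.

\begin{corollary}\label{cor:faithful}
Let $\sigma\in\Gal(\Qbar/\QQ)$ be neither the identity nor complex conjugation. There are smooth projective varieties $X$ and $Y$ over $\Qbar$ such that $X^\sigma$ is homeomorphic but not diffeomorphic to $X$, and $Y^\sigma$ is homotopy equivalent but not homeomorphic to $Y$.
\end{corollary}

Now let $K$ be a totally real Galois field with group $S_n$. Item (2) gives $n!$ pairwise non-homeomorphic projective manifolds in one simply-connected homotopy type, permuted simply transitively by $S_n$. So the abelian symmetry of \cite{Sullivan} and \cite{HZ1} does not extend from formal manifolds to actual ones. There is no conflict between the two statements. The formal theory compares conjugates through their canonical \'etale equivalence, and that equivalence need not come from a continuous map.

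Our varieties are products of projective bundles, and their dimension is large and grows with $K$. We do not know whether the restriction to $\MM$ in the simply-connected case is necessary (Question \ref{q:M}).

The paper has three parts. We first construct exotic pairs of varieties over $\QQ$, then varieties whose topology detects the embeddings of $K$, and finally we couple the two.

\medskip
\textbf{Exotic Pairs over $\QQ$}

Gauge theory gives many homeomorphic surfaces which are not diffeomorphic, but its invariants are not available for products. We need a pair which is distinguished by a characteristic class.

\begin{theorem}[Theorem \ref{thm:pairs}]
For every prime $l\equiv 7\pmod 8$ with $l>7$ there are simply-connected smooth projective varieties $F,F'$ over $\QQ$ of dimension $l+2$, and a homeomorphism $F\to F'$, such that the power sums of degree $(l+1)/2$ of their Chern roots differ by a class of order $l$.
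\end{theorem}

The source of this torsion is Milnor's discovery that integral Pontryagin classes are not topological invariants \cite{Milnor}. We realize his phenomenon by line bundles on a projective approximation to a classifying space, of the kind used in \cite{AH}. The homeomorphism comes from Kreck's modified surgery. To remove the bordism obstruction we cut by a hypersurface of highly divisible degree, an idea suggested by the theorem of Kreck and Traving on complete intersections \cite[\S8]{Kreck}.

\medskip
\textbf{Separating and Coupling}

Theorem \ref{thm:separate} provides a variety $B$ with finitely many ample classes, whose topology remembers an embedding of $K$. We take the product of all the conjugates of $B$, and attach a copy of $F$ or $F'$ to each factor by projective bundles. Conjugation moves the copies of $F'$ to other factors. A homeomorphism cannot see this change, while a diffeomorphism can. The use of blow-ups and auxiliary factors to make a cohomology ring remember geometric data goes back to Voisin \cite{Voisin}, and was applied to conjugate varieties in \cite{Charles} and \cite{Schreieder}.

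\tableofcontents

\subsection*{Terminologies and Notations}
\begin{itemize}
\item A variety is smooth, projective and geometrically connected unless stated otherwise. We fix $\Qbar\subset\CC$ and identify a variety over a subfield of $\Qbar$ with its complex manifold.
\item $\Gamma=\Gal(\Qbar/\QQ)$, and $c\in\Gamma$ is complex conjugation. Conjugates satisfy $(B^\rho)^\sigma=B^{\sigma\rho}$. Conjugating coordinates gives a diffeomorphism $B\to B^c$, which pulls $c_1(\LL^c)$ back to $-c_1(\LL)$ for each line bundle $\LL$.
\item For a complex vector bundle $V$, the class $s_e(V)\in H^{2e}(-;\ZZ)$ is the $e$-th power sum of the Chern roots, and $s_e(X)=s_e(TX)$. It is additive, $s_1=c_1$ and $s_2=p_1$. For even $e$ we have $2s_e(V)=s_e(V_\RR\otimes\CC)$, so diffeomorphisms preserve $2s_e(X)$.
\item A map is $n$-connected if it is bijective on $\pi_i$ for $i<n$ and surjective on $\pi_n$.
\item Let $\xi$ be a stable vector bundle on a finite complex $Z$, and let $Z^\xi$ be its Thom spectrum, with Thom class in degree $0$. A $(Z,\xi)$-manifold is a manifold $Y$ with a map $f:Y\to Z$ and a stable isomorphism of its normal bundle with $f^*\xi$. The bordism group of closed $j$-dimensional $(Z,\xi)$-manifolds is $\pi_j(Z^\xi)$, both in the smooth and in the $PL$ category \cite{Williamson}.
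\end{itemize}

The following definition is used throughout.

\begin{definition}\label{def:marked}
A \textbf{marked variety} is a variety of positive dimension with a non-empty finite ordered list of ample line bundles. Their first Chern classes are its \textbf{marks}. A continuous map between marked varieties is \textbf{marked} if it pulls each mark back to the corresponding mark in rational cohomology. We write $B\approx B'$ if there are marked maps $B\to B'$ and $B'\to B$.

If $B_1$ has marks $b_\alpha$ and $B_2$ has marks $a_\beta$, we give $B_1\times B_2$ the marks $b_\alpha+a_\beta$ and $b_\alpha+2a_\beta$ for all $\alpha,\beta$, in a fixed order.
\end{definition}

The classes $b_\alpha$ and $a_\beta$ are universal integral combinations of the marks of the product. By composing with the inclusion of a factor and the projection to a factor, we see that
\begin{equation}\label{eq:product}
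B_1\times B_2\approx B_1'\times B_2'\quad\Longrightarrow\quad B_1\approx B_1'\ \text{ and }\ B_2\approx B_2',
\end{equation}
whenever corresponding factors have the same number of marks.

\section{Exotic Pairs of Varieties over $\QQ$}\label{sec:pairs}

\begin{definition}\label{def:pair}
Let $e\geq1$ and let $R$ be a subring of $\QQ$. An \textbf{$(e,R)$-pair} consists of simply-connected marked varieties $F,F'$ over $\QQ$ of the same dimension, at least $3$, with equally many marks $a=(a_\beta)$ and $a'=(a'_\beta)$, subject to the following condition. There are homogeneous integral polynomials $S,\Delta$ of degree $e$ such that
\[
s_e(F)=S(a),\qquad s_e(F')=S(a')+\Delta(a'),\qquad \Delta(a')\neq0\ \text{ in }H^{2e}(F';R).
\]
\end{definition}

\begin{theorem}\label{thm:pairs}
\begin{enumerate}
\item For every prime $l\equiv7\pmod 8$ with $l>7$ there is a $\big(\frac{l+1}2,\ZZ_{(l)}\big)$-pair of dimension $l+2$ with a marked homeomorphism $F\to F'$.
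\item There is a $(2,\QQ)$-pair with a marked homotopy equivalence $F\to F'$.
\item There is a $(1,\QQ)$-pair with a marked diffeomorphism $F\to F'$.
\end{enumerate}
\end{theorem}

Items (2) and (3) are known examples of complete intersections; see Libgober--Wood \cite{LW} and Wang--Du \cite{WD}. We check them first. The rest of the section proves item (1).

\begin{fact}[\cite{Wall}, \cite{Jupp}, \cite{Zhubr}]\label{fact:six}
Consider closed, oriented, simply-connected smooth $6$-manifolds with torsion-free homology and $H^2=\ZZ h$. Suppose that two of them have the same $h^3$, $w_2$ and Euler characteristic. If their numbers $p_1h$ agree modulo $48$, there is a homotopy equivalence between them preserving $h$. If these numbers are equal, there is a diffeomorphism preserving $h$.
\end{fact}

\begin{proof}[Proof of Theorem \ref{thm:pairs}(2) and (3)]
Mark a smooth complete intersection threefold over $\QQ$ of multidegree $(d_1,\dots,d_r)$ by its hyperplane class $h$. Then $s_e=(4+r-\sum d_i^e)h^e$ and $6c_3=s_1^3-3s_1s_2+2s_3$. This gives the following table.
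\[
\begin{array}{l|rrrr}
\text{multidegree}&h^3&s_1/h&s_2/h^2&c_3/h^3\\ \hline
(15,14,3,3,2)&3780&-28&-434&-11792\\
(18,7,6,5)&3780&-28&-426&-11792\\ \hline
(70,16,16,14,7,6)&10536960&-119&-5683&-737160\\
(56,49,8,6,5,4,4)&10536960&-121&-5683&-737160
\end{array}
\]
The class $w_2$ is the reduction of $s_1$, and $8\cdot3780$ is divisible by $48$. By Fact \ref{fact:six}, the first two rows prove (2) and the last two prove (3).
\end{proof}

\subsection{A $PL$-Trivial Combination of Line Bundles}

Fix a prime $l\equiv7\pmod 8$ with $l>7$, so that $l\geq23$. Put
\[
k=\frac{l+1}4,\qquad e=2k,\qquad n=4k+1=l+2 .
\]
Since $2$ is a square modulo $l$ and $2k-1=(l-1)/2$, the prime $l$ divides $2^{2k-1}-1$.

Let $L$ be the universal line bundle on $\CP^\infty$ and let $x=c_1(L)$. Let $T_\infty$ be the unit sphere bundle of $L\oplus L^{l}$, and let $T$ be its restriction to $\CP^{n+1}$. Both are simply-connected, $T$ has dimension $2l+9$, and $T\to T_\infty$ is $(2n+3)$-connected. The Gysin sequence gives
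\[
H^*(T_\infty;\ZZ)=\ZZ[x]/(lx^2).
\]
In particular $x^e$ has order $l$ in $H^{4k}(T;\ZZ)$. Since $K^1(\CP^{n+1})=0$, the Gysin sequence in $K$-theory shows that $K^0(T)$ is additively generated by the powers of $L$.

\begin{lemma}\label{lem:delta}
There is $\delta\in\widetilde K^0(T)$ such that $l\delta=0$, $s_e(\delta)=e!\,x^e\neq0$, and the underlying stable $PL$ bundle of $\delta$ is trivial.
\end{lemma}

\begin{proof}
The stable stems $\pi_j^s$ have order prime to $l$ for $0<j<2l-3$. We have $\dim T=2l+9<3l-2=4k+2l-3$. Hence the map from stable cohomotopy $\pi^{4k}_s(T)$ to $H^{4k}(T;\ZZ)$ is an isomorphism at $l$. So there is a stable map $u:T\to S^{4k}$ with $lu=0$ which pulls the fundamental class back to $x^e$.

The maps $BU\to BO\to BPL$ are infinite loop maps \cite{BV}. We may therefore compose $u$ with elements of $\pi_{4k}$ of these spaces, and composition is bilinear. Put $\delta=\beta\circ u$, where $\beta$ is the generator of $\pi_{4k}(BU)$ with Chern character $1$. Then $l\delta=0$. The map $\delta$ lifts to the $(4k-1)$-connected cover of $BU$, whose fundamental class pulls back to $x^e$. On that cover $s_e$ is $e!$ times the fundamental class. Thus $s_e(\delta)=e!\,x^e$, which is non-zero because $e<l$.

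It remains to show that the image of $\pi_{4k}(BO)$ in $\pi_{4k}(BPL)$ is divisible by $l$. Indeed, if $\beta$ maps to $l\beta'$, then $\delta$ maps to $\beta'\circ(lu)=0$.

The groups $\pi_{4k}(BG)=\pi^s_{l}$ and $\pi_{4k+1}(BG)=\pi^s_{l+1}$ have order prime to $l$, and $\pi_{4k}(G/PL)=\ZZ$. Hence $\pi_{4k}(BPL)\otimes\ZZ/l=\ZZ/l$. There is an exact sequence
\[
\pi_{4k}(BO)\to\pi_{4k}(BPL)\to\pi_{4k-1}(PL/O)\to\pi_{4k-1}(BO)=0 ,
\]
whose third term is the group $\Theta_{4k-1}$ of homotopy spheres \cite{HM}. The order of its subgroup $bP_{4k}$ is divisible by $2^{2k-1}-1$ \cite[\S7]{KM}, hence by $l$. So the surjection $\pi_{4k}(BPL)\otimes\ZZ/l\to\Theta_{4k-1}\otimes\ZZ/l$ is an isomorphism, and $\pi_{4k}(BO)$ maps to zero modulo $l$.
\end{proof}

\subsection{Hypersurface Sections and Torsion in Bordism}

Let $A$ be a complex line bundle on a finite complex $Z$. The zero section of $A$ induces a homomorphism
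\[
z_A:\pi_j(Z^\xi)\to\pi_{j-2}(Z^{\xi+A}).
\]
It sends a $(Z,\xi)$-manifold to the zero locus of a transverse section of the pullback of $A$.

\begin{lemma}\label{lem:cut}
For every $t\geq1$ there is $m\geq1$ such that $z_{A^m}$ kills all elements of order dividing $t$.
\end{lemma}

\begin{proof}
Let $S^{A^m}$ be the fiberwise one-point compactification of $A^m$. The zero section is a fiberwise stable map $S^0\to S^{A^m}$ over $Z$. Call its class $\varepsilon_m$. The map which such a class induces on Thom spectra is additive in the class, so it suffices to make $\varepsilon_m$ divisible by $t$. By naturality we may assume that $Z=\CP^a$ and that $A$ is the universal bundle.

Let $\mathbb S/t$ be the Moore spectrum, and let $C_m$ be the group of homotopy classes of sections of the bundle of spectra $S^{A^m}\wedge\mathbb S/t$ over $\CP^a$. We must make the image of $\varepsilon_m$ in $C_m$ vanish. Let $C_m^i\subset C_m$ be the kernel of restriction to $\CP^{i-1}$. The image of $\varepsilon_1$ lies in $C^1_1$, because $\pi_0(S^2\wedge\mathbb S/t)=0$.

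Let $\psi:\CP^a\to\CP^a$ raise the coordinates to the power $t^2$. It pulls $A^m$ back to $A^{mt^2}$ and $\varepsilon_m$ back to $\varepsilon_{mt^2}$. For $i\geq1$, the restriction to $\CP^i$ of an element of $C^i_m$ comes from the relative group
\[
H^{2i}\big(\CP^i,\CP^{i-1};\pi_{2i}(S^2\wedge\mathbb S/t)\big).
\]
This group is killed by $t^2$, and $\psi^*$ acts on it as multiplication by $t^{2i}$. Hence $\psi^*C^i_m\subset C^{i+1}_{mt^2}$. Since $C_m^{a+1}=0$, the exponent $m=t^{2a}$ works.
\end{proof}

\subsection{Proof of Theorem \ref{thm:pairs}(1)}

We use the following two results.

\begin{fact}[{\cite[Part II, \S1.2]{GM}}]\label{fact:GM}
Let $U\subset\PP^N_\CC$ be smooth, connected and locally closed. If $Q$ is the intersection of $U$ with a general linear subspace and $\dim Q=d$, then $Q\to U$ is $d$-connected.
\end{fact}

\begin{fact}[{\cite[Theorem 5 and Corollary 4]{Kreck}}]\label{fact:Kreck}
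Let $n\geq3$ be odd and let $Z$ be simply-connected. Let $Y_0,Y_1$ be bordant closed smooth $(Z,\xi)$-manifolds of dimension $2n$ whose maps to $Z$ are $n$-connected. If their Euler characteristics agree, then there is a diffeomorphism $Y_0\to Y_1$ compatible with their normal $(n-1)$-smoothings. In particular it commutes with the pullback maps from $H^2(Z;\ZZ)$.
\end{fact}

Put $Z_\infty=T_\infty\times\CP^\infty$ and $Z=T\times\CP^{n+1}$. The inclusion $Z\to Z_\infty$ is $(2n+3)$-connected. Let $H$ be the universal line bundle on the second factor. A \emph{monomial} is a line bundle $L^iH^j$ with $i,j\in\ZZ$.

\begin{lemma}\label{lem:ambient}
For every $d\geq3$ there are a variety $Q$ over $\QQ$ of dimension $d$ and a $d$-connected map $Q\to Z_\infty$, such that $L$ and $H$ pull back to algebraic line bundles over $\QQ$, and $TQ$ is an integral combination of monomials in $K^0(Q)$.
\end{lemma}

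\begin{proof}
Let $\mathbb G_m^2$ act on $P=(\mathbb A^2\smallsetminus0)\times\mathbb A^d\times\mathbb A^d$ by
\[
(s,t)\cdot(y_0,y_1,v,w)=(sy_0,\,s^ly_1,\,tv,\,stw).
\]
The quotient of the open set $(v,w)\neq0$ is a possibly singular projective toric variety $\overline U$ over $\QQ$ of dimension $2d$. On this open set the action is free, except where $y_0=0$ and one of $v,w$ vanishes. Let $U\subset\overline U$ be the quotient of the free locus. It is smooth, and $\overline U\smallsetminus U$ has dimension $d-1$.

The Borel construction of $P(\CC)$ is homotopy equivalent to $Z_\infty$. The complement of the free locus in $P$ has codimension $d+1$, so the resulting map $U\to Z_\infty$ is $(2d+1)$-connected. The bundles $L$ and $H$ pull back to the algebraic line bundles associated with the characters $s$ and $t$. The Euler sequence gives $TU+2=L+L^l+dH+dLH$.

Let $Q$ be the intersection of $\overline U$ with $d$ general hyperplanes defined over $\QQ$. It misses $\overline U\smallsetminus U$, so it is smooth and projective, and $Q\to U$ is $d$-connected by Fact \ref{fact:GM}. In particular every line bundle on $Q$ is topologically a monomial. This applies to the summands of the normal bundle of $Q$ in $U$, which proves the last assertion.
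\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pairs}(1)]
\emph{Step 1: two complete intersections.} Write the class of Lemma \ref{lem:delta} as $\delta=V'-V$, where $V$ and $V'$ are each a direct sum of $r$ powers of $L$. These sums are defined on all of $T_\infty$. They have the same first Chern class, because $\delta$ is torsion. Since $H^{i}(T_\infty;\QQ)=0$ for $i>2$, all their rational Chern classes agree.

Take $Q$ of dimension $n+1+r$ from Lemma \ref{lem:ambient}. Choose a monomial $A_0$ which is ample on $Q$, and put $A=A_0^{l^j}$ with $j$ large. Then $A$ and all the summands of $V\otimes A$ and $V'\otimes A$ are very ample on $Q$. In $K^0(Z)$ we have $A-1\equiv(A_0-1)^{l^j}=0$ modulo $l$. As $l\delta=0$, this gives
\begin{equation}\label{eq:delta}
V'\otimes A-V\otimes A=\delta\quad\text{in }K^0(Z).
\end{equation}

Let $Y,Y'\subset Q$ be the zero loci of general sections over $\QQ$ of $V\otimes A$ and $V'\otimes A$. They are varieties of dimension $n+1$. Their maps to $Z_\infty$ can be deformed into $Z$. Let $\nu\in K^0(Z)$ be the combination of monomials which represents $-TQ$. Then $Y$ is a $(Z,\xi)$-manifold and $Y'$ is a $(Z,\xi')$-manifold, where
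\[
\xi=\nu+V\otimes A,\qquad \xi'=\nu+V'\otimes A .
\]

\emph{Step 2: a $PL$ bordism.} By \eqref{eq:delta} and Lemma \ref{lem:delta}, there is an orientation-preserving stable $PL$ isomorphism $\xi\cong\xi'$. It makes $Y$ a $PL$ $(Z,\xi')$-manifold. It also gives equivalences $Z^{\xi}\simeq Z^{\xi'}$ and $Z^{\xi+A^m}\simeq Z^{\xi'+A^m}$, which commute with $z_{A^m}$.

The Hurewicz and Thom isomorphisms give
\[
\pi_{2n+2}(Z^{\xi'})\otimes\QQ\cong H_{2n+2}(Z;\QQ)\cong H_{2n+2}(Z_\infty;\QQ).
\]
The fundamental classes of $Y$ and $Y'$ already agree in $H_{2n+2}(Q;\QQ)$, since they are dual to $c_r(V\otimes A)$ and $c_r(V'\otimes A)$. Hence $[Y]-[Y']$ has finite order in $\pi_{2n+2}(Z^{\xi'})$. By Lemma \ref{lem:cut} it is killed by some $z_{A^m}$. Let $F\subset Y$ and $F'\subset Y'$ be the zero loci of general sections of $A^m$ over $\QQ$. They are varieties of dimension $n$, and they are bordant as $PL$ $(Z,\xi'+A^m)$-manifolds.

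\emph{Step 3: the homeomorphism.} The stable normal bundle of such a bordism is identified with a vector bundle, compatibly with the smooth structure of $F'$. By smoothing theory \cite{HM}, the bordism has a smooth structure which extends that of $F'$ and has this normal bundle. Let $F''$ be the induced smoothing of the other end. Then $F''$ and $F'$ are smoothly bordant over $(Z,\xi'+A^m)$, and $F''$ has the same underlying space as $F$.

By the Lefschetz theorem and Lemma \ref{lem:ambient}, the maps from $F$ and $F'$ to $Z$ are $n$-connected. The Euler characteristics of $F$ and $F'$ are given by the same integral over $Q$, because $V$ and $V'$ have the same rational Chern classes. Since $n$ is odd, Fact \ref{fact:Kreck} gives a diffeomorphism $F''\to F'$. This is a homeomorphism $F\to F'$ which preserves the classes coming from $H^2(Z;\ZZ)$.

\emph{Step 4: the marks.} The ample cone of $Q$ is open in $H^2(Q;\RR)$. So we can choose two ample monomials whose classes form a basis of $H^2(Q;\ZZ)=H^2(Z;\ZZ)$. Use them to mark $F$ and $F'$. The homeomorphism of Step 3 is then marked. The classes $S=-s_e(\xi+A^m)$ and $\Delta=-s_e(\delta)=-e!\,x^e$ are integral polynomials of degree $e$ in this basis. They satisfy the two equations of Definition \ref{def:pair}. Finally $2e<n$, so $x^e$ still has order $l$ on $F'$, and $\Delta\neq0$ in $H^{2e}(F';\ZZ_{(l)})$.
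\end{proof}

\section{Marked Varieties Which Detect Galois Automorphisms}\label{sec:separate}

An abelian variety $A$ over $\Qbar$ has complex multiplication (CM) if $\End^0(A)=\End(A)\otimes\QQ$ contains a commutative semisimple subalgebra of dimension $2\dim A$. Such a subalgebra is its own commutant in $\End(H_1(A;\QQ))$. So the commutant of $\End^0(A)$ is commutative.

\begin{definition}\label{def:M}
Let $(A,\lambda)$ be a polarized abelian variety over $\Qbar$. An element $\sigma\in\Gamma$ \textbf{fixes} $(A,\lambda)$ if there is an isomorphism $A\to A^\sigma$ which carries $\lambda$ to $\lambda^\sigma$ and every endomorphism $\theta$ to $\theta^\sigma$. The elements which fix all polarized CM abelian varieties form a closed normal subgroup of $\Gamma$. We write $\MM$ for its fixed field.
\end{definition}

The field $\MM$ contains the $j$-invariants of all CM elliptic curves. It also contains every Galois CM field $C$. Indeed, if $\sigma|_C\neq1$, choose a CM type $\Phi\subset\Gal(C/\QQ)$ which contains $1$ and not $\sigma|_C$. If $A$ has type $\Phi$, then $A^\sigma$ has type $\sigma\Phi\neq\Phi$, so $\sigma$ does not fix $A$ for any polarization. It follows that $\MM$ contains all CM fields and all totally real fields.

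\begin{theorem}\label{thm:separate}
For every number field $K\subset\Qbar$ there is a marked variety $B$ over $\Qbar$ such that, for all $\rho,\rho'\in\Gamma$,
\[
B^\rho\approx B^{\rho'}\quad\Longrightarrow\quad\rho|_K=\rho'|_K .
\]
If $K\subset\MM$, then $B$ can be chosen with all its conjugates simply-connected.
\end{theorem}

We first treat one automorphism at a time. The top self-intersection number of a mark is positive and invariant under conjugation. So a marked map $B\to B^\sigma$ has degree one. It is therefore surjective on fundamental groups and split injective on integral cohomology.

\subsection{The Simply-Connected Case}

\begin{proposition}\label{prop:CM}
If $\sigma\in\Gamma$ is non-trivial on $\MM$, then there is a rational marked variety $B$ with $B\not\approx B^\sigma$.
\end{proposition}

\begin{proof}
Choose a polarized CM abelian variety $(A_0,\lambda_0)$ which is not fixed by $\sigma$. Put $A=A_0\times A_0$ and $g=\dim A$. Choose very ample classes $m_1,\dots,m_a$ which span $\mathrm{NS}(A)\otimes\QQ$, with $m_1$ a multiple of $\lambda_0\times\lambda_0$. Let $E_\alpha$ be the Riemann form of $m_\alpha$ on $H_1(A;\ZZ)$, and write $E_\alpha(v,w)=E_1(\theta_\alpha v,w)$. The $\theta_\alpha$ span the space of elements of $\End^0(A)$ fixed by the Rosati involution \cite[\S21]{Mumford}. This space contains the matrices
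\[
\begin{pmatrix}1&0\\0&0\end{pmatrix},\qquad\begin{pmatrix}0&0\\0&1\end{pmatrix},\qquad\begin{pmatrix}0&\theta\\ \theta^\dagger&0\end{pmatrix}\quad(\theta\in\End^0(A_0)),
\]
where $\dagger$ is the Rosati involution of $\lambda_0$. So the $\theta_\alpha$ generate the algebra $\End^0(A)$.

Embed $A$ with codimension $q\geq2$ in a product of $a$ projective spaces, in such a way that the hyperplane class $h_\alpha$ restricts to $m_\alpha$. Let $B$ be the blow-up along $A$, with exceptional divisor $j:D\to B$ and projection $p:D\to A$. Mark $B$ by ample classes which span the same rational vector space as the $h_\alpha$ and $[D]$. The map $u\mapsto\tilde u=j_*p^*u$ is an isomorphism $H^1(A;\ZZ)\to H^3(B;\ZZ)$, and
\begin{equation}\label{eq:form}
\int_B\tilde u\,\tilde v\,h_\alpha^{g-1}[D]^{q-2}=(-1)^{q-1}\int_Au\,v\,m_\alpha^{g-1}.
\end{equation}
Up to a universal sign, the integral on the right is $\frac1g\int_Am_\alpha^g$ times the value on $(u,v)$ of the form inverse to $E_\alpha$. The same statements hold for $B^\sigma$, with the same constants.

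Suppose that there is a marked map $B\to B^\sigma$. It preserves the $h_\alpha$ and $[D]$. On $H^3$ it is a split injection between free groups of rank $2g$, hence an isomorphism. By \eqref{eq:form}, its transpose is an isomorphism
\[
f:H_1(A;\ZZ)\to H_1(A^\sigma;\ZZ)
\]
which carries each $E_\alpha$ to the Riemann form of $m_\alpha^\sigma$. Hence $f\theta_\alpha=\theta_\alpha^\sigma f$ for all $\alpha$, and so $f\theta=\theta^\sigma f$ for all $\theta\in\End^0(A)$.

Let $J$ be the complex structure on $H_1(A;\RR)$, and let $J'$ be the one transported from $A^\sigma$ by $f$. Both commute with $\End^0(A)$. Since $A$ has CM, they commute with each other. If $J\neq J'$, then $J^{-1}J'$ is a non-trivial involution, so $J'v=-Jv$ for some $v\neq0$. This is impossible, since the quadratic forms $E_1(v,Jv)$ and $E_1(v,J'v)$ are definite of the same sign.

Thus $f$ comes from an isomorphism of abelian varieties $A\to A^\sigma$, which is necessarily defined over $\Qbar$. It commutes with the projector onto the first factor. Its restriction to that factor shows that $\sigma$ fixes $(A_0,\lambda_0)$, a contradiction.
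\end{proof}

\subsection{Proof of Theorem \ref{thm:separate}}

For the remaining automorphisms we use Beauville surfaces. These are defined over $\Qbar$, and they are quotients of products of two curves by free actions of finite groups.

\begin{fact}[\cite{GJ}]\label{fact:GJ}
For every $\sigma\in\Gamma\smallsetminus\{1,c\}$ there is a Beauville surface $B$ such that $\pi_1(B)$ and $\pi_1(B^\sigma)$ are not isomorphic.
\end{fact}

\begin{corollary}\label{cor:any}
For every $\sigma\neq1$ there is a marked variety $B$ with $B\not\approx B^\sigma$.
\end{corollary}

\begin{proof}
The case $\sigma=c$ follows from Proposition \ref{prop:CM}. Otherwise take $B$ from Fact \ref{fact:GJ}, with any mark. If $B\approx B^\sigma$, there are surjections $\pi_1(B)\to\pi_1(B^\sigma)\to\pi_1(B)$. The group $\pi_1(B)$ contains a product of surface groups with finite index. So it is finitely generated and residually finite, hence Hopfian. Then both surjections are isomorphisms, a contradiction.
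\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:separate}]
The set of pairs $(\rho,\rho')\in\Gamma^2$ with $\rho|_K\neq\rho'|_K$ is compact. For such a pair, $\sigma=\rho'\rho^{-1}$ is non-trivial. If $K\subset\MM$, it is non-trivial on $\MM$, because $\MM$ is Galois over $\QQ$. Choose $B_0$ with $B_0\not\approx B_0^\sigma$, using Proposition \ref{prop:CM} if $K\subset\MM$ and Corollary \ref{cor:any} otherwise. Then $B_1=B_0^{\rho^{-1}}$ satisfies $B_1^\rho\not\approx B_1^{\rho'}$.

The marked variety $B_1$ is defined over a number field, so the same holds on a neighborhood of $(\rho,\rho')$. Finitely many such neighborhoods cover our compact set. By \eqref{eq:product}, the product $B$ of the corresponding varieties has the required property. If $K\subset\MM$, then all conjugates of $B$ are rational, hence simply-connected.
\end{proof}

\section{Manifold Structures and Galois Symmetry}\label{sec:main}

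In this section we couple the varieties of Sections \ref{sec:pairs} and \ref{sec:separate}. A plain product would forget which copy of $F'$ belongs to which conjugate of $B$. We use projective bundles to record this in the cohomology ring.

\subsection{Making Marks Homotopy Invariant}

Fix integers $d\geq4$ and $r\geq1$, and a non-empty finite set $I$. Put
\[
w=d\,|I|,\qquad N_j=(r+j)(w+1)\quad(1\leq j\leq r).
\]
Let $W$ be a marked variety of dimension $d$ with line bundles $\Lambda_1,\dots,\Lambda_r$ and marks $\lambda_1,\dots,\lambda_r$. Define $\widehat W$ to be the fiber product over $W$ of the $r$ bundles of lines
\[
\PP\big(\Lambda_j^{2}\oplus\Lambda_j^{-1}\oplus\Lambda_j^{-1}\oplus\mathcal O^{\oplus(N_j-2)}\big).
\]
The projection $\widehat W\to W$ has a section. Let $\zeta_j$ be the class of $\mathcal O(1)$ on the $j$-th bundle. The cohomology of $\widehat W$ is generated over that of $W$ by the $\zeta_j$, with the relations
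\begin{equation}\label{eq:relation}
\zeta_j^{N_j+1}-3\lambda_j^2\zeta_j^{N_j-1}+2\lambda_j^3\zeta_j^{N_j-2}=0 .
\end{equation}

\begin{proposition}\label{prop:rigid}
For $i\in I$, let $W_i$ and $W_i'$ be marked varieties of dimension $d$ with $r$ marks each. Put $X=\prod_i\widehat W_i$ and $X'=\prod_i\widehat{W_i'}$, with classes $\lambda_{ij},\zeta_{ij}$ and $\lambda'_{ij},\zeta'_{ij}$. For every homotopy equivalence $f:X\to X'$ there are a permutation $\pi$ of $I$ and signs $\epsilon_i$ such that
\[
f^*\lambda'_{\pi(i)j}=\epsilon_i\lambda_{ij},\qquad f^*\zeta'_{\pi(i)j}=\epsilon_i\zeta_{ij}\qquad\text{in }H^2(X;\QQ)
\]
for all $i$ and $j$.
\end{proposition}

\begin{proof}
We use rational coefficients, and put $W=\prod W_i$ and $W'=\prod W'_i$. For $y\in H^2(X)$, let $\hgt(y)$ be the largest $m\geq0$ with $y^m\neq0$. Write $y=\mu+\sum c_{ij}\zeta_{ij}$ with $\mu\in H^2(W)$, and let $N(y)$ be the sum of the $N_j$ over the pairs $(i,j)$ with $c_{ij}\neq0$. The class $y^{N(y)}$ is non-zero on a fiber of $X\to W$, and $y$ is pulled back from a variety of dimension $N(y)+w$. Hence
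\[
N(y)\leq\hgt(y)\leq N(y)+w .
\]
We have $N_1>w$, $N_{j+1}>N_j+w$ and $2N_1>N_r+w$. So $\hgt(y)\leq w$ exactly when $y\in H^2(W)$. Similarly, $N_j\leq\hgt(y)\leq N_j+w$ exactly when $y$ has a single non-zero coefficient and its second index is $j$. The same holds on $X'$.

The map $f^*$ preserves heights. It therefore maps $H^2(W')$ onto $H^2(W)$, and for each $j$ there is a permutation $\pi_j$ of $I$ with
\[
f^*\zeta'_{\pi_j(i)j}=\epsilon_{ij}(\zeta_{ij}+\mu_{ij}),\qquad\mu_{ij}\in H^2(W).
\]
Here $\epsilon_{ij}=\pm1$, because the $\zeta_{ij}$ form a basis of $H^2(X;\ZZ)/H^2(W;\ZZ)$, and likewise on $X'$.

Fix $i$ and $j$, drop them from the notation, and put $y=\epsilon f^*\lambda'_{\pi_j(i)j}\in H^2(W)$. Pulling back \eqref{eq:relation} gives
\[
(\zeta+\mu)^{N+1}-3y^2(\zeta+\mu)^{N-1}+2y^3(\zeta+\mu)^{N-2}=0 .
\]
Subtract the relation \eqref{eq:relation} for $\zeta$, and use that $1,\zeta,\dots,\zeta^N$ are linearly independent over $H^*(W)$. The coefficient of $\zeta^N$ gives $\mu=0$. The next two coefficients give $y^2=\lambda^2$ and $y^3=\lambda^3$. Therefore
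\[
(y-\lambda)\lambda^2=y^3-\lambda^3=0 .
\]
Since $\lambda$ is ample on $W_i$ and $d\geq4$, the hard Lefschetz theorem shows that multiplication by $\lambda^2$ is injective on $H^{\leq2}(W_i)$. By the K\"unneth formula it is injective on $H^2(W)$. Thus $y=\lambda$.

It remains to see that $\pi_j$ and $\epsilon_{ij}$ do not depend on $j$. The product $\lambda_{i1}^d\lambda_{i'j}$ vanishes exactly when $i=i'$, and the same holds on $X'$. This gives $\pi_j=\pi_1$. On both $X$ and $X'$, the class $\lambda_{i1}^{d-1}\lambda_{ij}$ is a positive multiple of $\lambda_{i1}^d\neq0$. This gives $\epsilon_{ij}=\epsilon_{i1}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

We treat the three items together.

\emph{Step 1: the construction.} View $K$ as a subfield of $\Qbar$ and take $B$ from Theorem \ref{thm:separate}. Let $K'\supset K$ be a finite Galois extension of $\QQ$ over which $B$ and its line bundles are defined. Put $I=\Gal(K'/\QQ)$.

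Take an $(e,R)$-pair $F,F'$ from the item of Theorem \ref{thm:pairs} with the same number as the item being proved. In item (1) there are infinitely many choices for $l$. We choose one which divides neither the top self-intersection number of the first mark of $B$, nor the order of the torsion subgroup of any $H_1(B^\rho;\ZZ)$.

For a subset $J\subset I$, put $F_\rho=F'$ if $\rho\in J$ and $F_\rho=F$ otherwise. The marked varieties $W_\rho=B^\rho\times F_\rho$ all have the same dimension $d\geq4$ and the same number $r$ of marks. Define
\[
X_J=\prod_{\rho\in I}\widehat W_\rho .
\]
It is simply-connected if all the $B^\rho$ are.

Since $F$ and $F'$ are defined over $\QQ$, reordering the factors gives isomorphisms $(X_J)^\sigma\cong X_{\sigma J}$, compatible with composition in $\sigma$. For $J=\Gal(K'/K)$ they form a descent datum on a projective variety. So this $X_J$ descends to a variety $X$ over $K$. For every embedding $\tau$ we have
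\[
X_\tau=X_{J(\tau)},\qquad J(\tau)=\{\rho\in I:\rho|_K=\tau\}.
\]

\emph{Step 2: the weaker equivalence.} Let $\phi:F\to F'$ be the marked map of Theorem \ref{thm:pairs}. As $H^2(F;\ZZ)$ is torsion-free, $\phi$ pulls the line bundles of $F'$ back to those of $F$, as topological bundles. So $\widehat{B^\rho\times F}$ is the pullback of the fiber bundle $\widehat{B^\rho\times F'}$ along $\mathrm{id}\times\phi$, and this holds smoothly if $\phi$ is smooth. Hence the $X_J$ are all homeomorphic in item (1), homotopy equivalent in item (2), and diffeomorphic in item (3).

\emph{Step 3: a stronger equivalence respects the copies of $F'$.} Let $J=J(\tau)$ and $J'=J(\tau')$. Let $f:X_J\to X_{J'}$ be a diffeomorphism in item (1), a homeomorphism in item (2), and a diffeomorphism preserving $c_1$ in item (3). In each case
\begin{equation}\label{eq:invariance}
f^*s_e(X_{J'})=s_e(X_J)\quad\text{in }H^{2e}(X_J;R).
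\end{equation}
In item (1) this holds because $e$ is even and $2$ is a unit in $R$. In item (2) it is the topological invariance of rational Pontryagin classes \cite{Novikov}. In item (3) it is the hypothesis.

Let $b_\rho$, $a_\rho$ and $\zeta_\rho$ denote the lists of marks of $B^\rho$, marks of $F_\rho$ and classes $\zeta_{\rho j}$ on $X_J$. Use primes for $X_{J'}$. By Proposition \ref{prop:rigid} and the remark after Definition \ref{def:marked}, there are a permutation $\pi$ and signs $\epsilon_\rho$ with
\begin{equation}\label{eq:marks}
f^*\big(b'_{\pi(\rho)},a'_{\pi(\rho)},\zeta'_{\pi(\rho)}\big)=\epsilon_\rho\,(b_\rho,a_\rho,\zeta_\rho).
\end{equation}
This holds in $H^2(X_J;R)$, since that group is torsion-free; in item (1) we use the choice of $l$. In item (3) all the signs are $+1$, because $c_1(X_J)\equiv\sum(N_j+1)\zeta_{\rho j}$ modulo classes from the base. In the other two items $e$ is even. So $\epsilon_\rho^e=1$ in every case.

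By additivity, Definition \ref{def:pair} and the relative Euler sequences,
\[
s_e(X_J)=\sum_{\rho\in I}s_e(B^\rho)+\sum_{\rho\in I}P(b_\rho,a_\rho,\zeta_\rho)+\sum_{\rho\in J}\Delta(a_\rho),
\]
where $P$ is a homogeneous integral polynomial of degree $e$ which depends on neither $\rho$ nor $J$. By \eqref{eq:marks}, $f^*$ carries the middle sum for $J'$ to the middle sum for $J$.

To remove the first sum, let $\omega$ be the product over $\rho\in I$ of the top powers of the first marks of the $B^\rho$. Define $\omega'$ in the same way on $X_{J'}$. These classes annihilate every $s_e(B^\rho)$, and $f^*\omega'=\pm\omega$. Multiplying \eqref{eq:invariance} by $\omega$ therefore gives
\[
\omega\cdot\sum_{\rho\in J}\Delta(a_\rho)=\omega\cdot\sum_{\pi(\rho)\in J'}\Delta(a_\rho).
\]
The cohomology of $\prod W_\rho$ injects into that of $X_J$, and $\omega$ is a unit of $R$ times the class of a point of $\prod B^\rho$. Integrating over $\prod B^\rho$, we find that the two sums are equal in $H^{2e}(\prod F_\rho;R)$. Restrict this equality to a factor $F_\rho=F'$ with $\rho\in J$. The left side becomes $\Delta(a')\neq0$. The right side becomes $0$ unless $\pi(\rho)\in J'$. Hence $\pi(J)\subset J'$.

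\emph{Step 4: conclusion.} Choose $\rho\in J$ and put $\rho'=\pi(\rho)\in J'$. Include $B^\rho$ in $\prod_{i\in I} W_i$ as a factor, and lift it to $X_J$ by a section. By \eqref{eq:marks}, the composition
\[
B^\rho\to X_J\xrightarrow{\ f\ }X_{J'}\to B^{\rho'}
\]
pulls each mark back to $\epsilon_\rho$ times the corresponding mark. The map $f^{-1}$ gives a map in the other direction with the same property.

If $\epsilon_\rho=1$, then $B^\rho\approx B^{\rho'}$, and Theorem \ref{thm:separate} gives $\tau=\tau'$. This is always the case in item (3). If $\epsilon_\rho=-1$, compose both maps with the conjugation diffeomorphism between $B^{\rho'}$ and $B^{c\rho'}$. Then $B^\rho\approx B^{c\rho'}$, and Theorem \ref{thm:separate} gives $\tau=\overline{\tau'}$. Conversely, $X_\tau$ is always diffeomorphic to $X_{\bar\tau}$. This proves Theorem \ref{thm:main}. \qed

\subsection{The Remaining Simply-Connected Case}

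The field $\MM$ enters the proof only through Proposition \ref{prop:CM}. So the simply-connected statement would extend to any number field for which Theorem \ref{thm:separate} holds with simply-connected varieties. We expect that there are no further fields, by analogy with the action of $\Gamma$ on the connected components of Shimura varieties, but we have no proof.

\begin{question}\label{q:M}
Let $X$ be a simply-connected variety over $\Qbar$ of dimension at least $3$, and let $\sigma\in\Gal(\Qbar/\MM)$ be such that $X^\sigma$ is also simply-connected. Is $X^\sigma$ diffeomorphic to $X$?
\end{question}

Together with Theorem \ref{thm:main}, a positive answer would identify $\Gal(\MM/\QQ)$ as the group which replaces Sullivan's $\widehat\ZZ^\times$ for actual simply-connected manifolds.

\end{document}
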